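\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,bbm,enumitem}
\numberwithin{equation}{section}
\setenumerate[1]{label=(\roman*)}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbbm 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tO}{\widetilde O}
\newcommand{\hw}{\mathrm{hw}}

\title{\Large The essential singularity and the equation of state\\ of the two-dimensional wetting model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
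We study in equilibrium the system of sticky reflected diffusions on $\Z^2$ which describes a Gaussian interface above an attractive wall. In infinite volume, the fraction $\rho(\eps)$ of time which a coordinate spends on the wall vanishes below a critical stickiness $\eps_c$. We determine the critical behavior: there is $\kappa\in(0,\infty)$ such that, as $\tau\downarrow0$, both $\rho(\eps_c+\tau)$ and the free energy equal $\exp(-(\kappa+o(1))/\tau)$, and the mean height is asymptotic to $\kappa/(\sqrt{2\pi}\,\tau)$. Moreover, we obtain the equation of state in an external field near the critical point. Finally, for every $\eps<\eps_c$ we show that stickiness lowers the interface by at most a constant, in the sense of stochastic domination and uniformly in the domain.
\end{abstract}

\section{Introduction}

Let $\Lambda\subset\Z^2$ be finite, $\eps>0$ and $f\ge0$. We consider the sticky reflected diffusion
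\begin{equation}\label{SDE}
d\phi_x=\one_{\{\phi_x>0\}}\Big(\sqrt2\,dW_x+(\Delta\phi_x-f)\,dt\Big)+\frac1\eps\,\one_{\{\phi_x=0\}}\,dt,\qquad x\in\Lambda,
\end{equation}
where $\Delta\phi_x=\sum_{y\sim x}(\phi_y-\phi_x)$, $\phi=0$ outside $\Lambda$, and the $W_x$ are independent Brownian motions. This is the dynamical wetting model with stickiness $\eps$ and external field $f$. Its reversible measure is
\begin{equation}\label{measure}
\mu_{\Lambda,f,\eps}(d\phi)=\frac1{Z_{\Lambda,f,\eps}}\exp\Big(-\frac12\sum_{\{x,y\}:\,x\sim y}(\phi_x-\phi_y)^2-f\sum_x\phi_x\Big)\prod_{x\in\Lambda}\big(\one_{\{\phi_x>0\}}d\phi_x+\eps\delta_0(d\phi_x)\big).
\end{equation}
For $\eps=0$ this is the free field above a hard wall.

Grothaus and Vo{\ss}hall \cite{GV14} construct sticky reflected diffusions in bounded domains and show, by an ergodic theorem, that they spend a positive fraction of time on the boundary. The model (\ref{SDE}), one of their motivations, is treated in \cite{FGV16}; there the fraction of time with $\phi_x=0$ is $\mu_{\Lambda,f,\eps}(\phi_x=0)>0$. We ask how much of this stickiness survives as $\Lambda\uparrow\Z^2$. With $\Lambda_L=[-L,L]^2\cap\Z^2$ put
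\begin{gather*}
\rho(f,\eps)=\lim_{L\to\infty}\mu_{\Lambda_L,f,\eps}(\phi_0=0),\qquad h(f,\eps)=\lim_{L\to\infty}\mu_{\Lambda_L,f,\eps}(\phi_0),\\
F(\eps)=\lim_{L\to\infty}|\Lambda_L|^{-1}\log\big(Z_{\Lambda_L,0,\eps}/Z^{\rm free}_{\Lambda_L}\big),
\end{gather*}
where $Z^{\rm free}$ is the Gaussian partition function. We omit $f$ if it is zero. Caputo and Velenik \cite{CV00} proved that $\eps_c=\sup\{\eps:\rho(\eps)=0\}$, which is finite, is strictly positive. This is the wetting transition. We show that for some $\kappa\in(0,\infty)$
\begin{equation}\label{intro1}
\lim_{\tau\downarrow0}\tau\log\rho(\eps_c+\tau)=\lim_{\tau\downarrow0}\tau\log F(\eps_c+\tau)=-\kappa,\qquad\lim_{\tau\downarrow0}\tau\,h(\eps_c+\tau)=\frac\kappa{\sqrt{2\pi}},
\end{equation}
and that, as $f\downarrow0$ and $\tau\to0$ from either side,
\begin{equation}\label{intro2}
\frac f{\rho(f,\eps_c+\tau)}=\frac{\sqrt{8\pi}}{\eps_c}\Big(\frac\kappa{\log(1/f)}-\tau\Big)^++o\Big(|\tau|+\frac1{\log(1/f)}\Big).
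\end{equation}
We also prove pathwise delocalization for all $\eps\le\eps_c$. The constant $\kappa$ is a limit of covariances, for which we have no closed form.

In dimension one the critical behavior is known from renewal theory \cite{DGZ05}. In dimensions $d\ge3$ one has $\eps_c=0$ \cite{BDZ00}; see \cite{GL18} for the critical behavior with a square well potential. In dimension two it is known for the model without wall \cite{BV01} and for the integer valued solid-on-solid model at low temperature \cite{Lac18}. The hard wall alone is studied in \cite{BDG01,FLW26}. For (\ref{measure}) the closest results are due to Velenik, who obtained estimates in an external field and delocalization for small $\eps$ \cite{Vel04}, and localization for $\eps>\eps_c$ with bounds on the height in terms of the free energy \cite{Vel09}. The nature of the transition, its critical behavior and the missing pathwise estimates are Open Problems 9--11 of \cite{Vel06}; see also \cite{Bol02}. An essential singularity was predicted, for the so-called strong fluctuation regime, by the renormalization group arguments of Br\'ezin, Halperin and Leibler \cite{BHL83}; see also \cite{FH85}.

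Our starting point is a feature emphasized in \cite{GV14}: sticky reflection is given by a drift. In infinite volume the drift in (\ref{SDE}) has mean zero, which reads
\[
f/\rho=1/\eps-\big(\text{mean of $\Delta\phi_0-f$, given $\phi_0=0$}\big).
\]
The right hand side is monotone in $f$, and it is local. The problem is thus to compute how a perturbation at distance $r$ affects the four neighbors of a contact point. We show that the effect is asymptotic to a positive multiple of $1/\log r$. Several tools are borrowed. Integration by parts at a hard wall is used in \cite{Zam04}, and our differential inequalities are in the spirit of \cite{AB87}. The description of the field around an extreme point by a conditioned random walk of circle averages is due to Biskup and Louidor \cite{BL18}. We implement it on the metric graph of \cite{Lup16,LW18}.

Section \ref{secprel} contains notation and known facts. In Section \ref{secforce} we derive the balance of forces and a comparison with the hard wall. In Section \ref{secpalm} we analyze the field seen from a contact point, and in Section \ref{seccrit} we deduce the critical behavior. The main results are Theorems \ref{thmstate}, \ref{thmsing} and \ref{thmwet}.

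\section{Preliminaries}\label{secprel}

\subsection{General notation}

We always assume $0\le f\le1$ and $0\le\eps\le\eps_c+1$. The constants $c,C\in(0,\infty)$ do not depend on $\Lambda,f,\eps$. We put
\[
\lambda=\sqrt{8\pi},\qquad f=e^{-4\pi N},
\]
and whenever $N$ appears it is large. Stochastic domination is written $\preceq$. For $\mu=\mu_{\Lambda,f,\eps}$ and $x\in\Lambda$ let $\mu^x=\mu_{\Lambda\setminus\{x\},f,\eps}$ and
\[
U(x)=\mu(\phi_x),\qquad p_x=\frac{Z_{\Lambda\setminus\{x\},f,\eps}}{Z_{\Lambda,f,\eps}},\qquad m_x=\mu^x(\Delta\phi_x)-f,\qquad q_x=p_x(1-\eps m_x).
\]
Then $p_x$ is the density of $\phi_x$ at $0+$, $\mu(\phi_x=0)=\eps p_x$, and $\partial_\eps\log Z=\sum_xp_x$.

\subsection{Correlation inequalities and the free energy}

The density in (\ref{measure}) is log-supermodular with respect to a product measure. We use the standard consequences \cite{KR80}, which also hold for site dependent parameters, for other boundary values, and without the wall. Increasing functions are positively correlated (FKG). The measure is stochastically increasing in the boundary values and decreasing in $f$ and $\eps$; with the wall it is increasing in $\Lambda$. The variables $(\one_{\{\phi_x>0\}})_{x\in V}$ satisfy FKG, and the conditional laws given these variables are monotone and satisfy FKG. Hence, for increasing $O,O'$ and $I=\{\phi>0\text{ on }V\}$,
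\begin{equation}\label{covcond}
\Cov(O,O')\ge\mu(I)\Cov(O,O'\mid I).
\end{equation}
Conditioning on the neighbors shows that $p_x$ is the mean of a bounded decreasing function. So $U(x),p_x,m_x$ have monotone limits $h,p,m$ as $\Lambda\uparrow\Z^2$, which depend only on $(f,\eps)$. Moreover, $\rho=\eps p$ is increasing in $f$ and in $\eps$.

We also use two facts from \cite{BrL76}. Marginals of log-concave functions are log-concave (Pr\'ekopa). Under a log-concave perturbation of a Gaussian measure, a centered linear functional is sub-Gaussian, with its Gaussian variance as variance parameter (Brascamp--Lieb).

\begin{lemma}\label{lemfree}
We have $F(\eps)=\int_0^\eps p(0,s)\,ds$ and
\begin{equation}\label{freeineq}
\frac1f\int_0^\eps p(f,s)\,ds+h(f,\eps)\le\frac{F(\eps)}f+\lambda N+C\log N.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Lambda=\Lambda_L$, $\eta=f/N$ and $v=(\eta-\Delta)^{-1}(0,0)=\frac1{4\pi}\log(1/\eta)+O(1)$. Tilt the free field by $\exp(-\frac\eta2\sum_\Lambda(\phi_x-\lambda v)^2)\le1$. The normalizing constant is at least $\exp(-(Cf+o(1))|\Lambda|)$. The tilted field is Gaussian, with variances at most $v$ and with means in $[0,\lambda v]$ which tend to $\lambda v$ away from the boundary. Since $e^{-\lambda^2v/2}\le C\eta$, by FKG it is positive with probability at least $\exp(-(C\eta+o(1))|\Lambda|)$. Its spatial average has variance at most $1/(\eta|\Lambda|)$, so the bound persists if we also require this average to be at most $\lambda v+C'$. Thus
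\[
\liminf_{L\to\infty}|\Lambda|^{-1}\log(Z_{\Lambda,f,0}/Z_\Lambda^{\rm free})\ge-f(\lambda N+C\log N).
\]
Letting $f\downarrow0$ gives $F(0)=0$ and hence the formula for $F$. By Jensen's inequality, $\log Z_{\Lambda,0,\eps}\ge\log Z_{\Lambda,f,\eps}+f\sum_xU(x)$. Together with $\partial_\eps\log Z=\sum_xp_x$ this yields (\ref{freeineq}).
\end{proof}

\subsection{Circle averages}

Let $a$ be the potential kernel, normalized by $a(0)=0$ and $\Delta a=\one_{\{0\}}$. It equals $1/4$ at the neighbors of $0$, changes by at most $1/4$ along an edge, and $a(z)=\frac1{2\pi}\log|z|+\text{const}+O(|z|^{-2})$. For this, and for the Harnack and gradient estimates for discrete harmonic functions, see \cite{LL10}. The set
\[
V_t=\{z\in\Z^2:0<a(z)\le t\}
\]
has cardinality of order $e^{4\pi t}$ for $t\ge1$.

We replace each edge by a unit interval. Deterministic functions are extended linearly. Fields are extended by adding independent standard Brownian bridges to the linear interpolation, which preserves the correlation inequalities. Let $D_t=\{a<t\}$ in this metric graph. On each edge $xy$ with $a(x)<t\le a(y)$ put the mass $a(y)-a(x)$ at the point where $a=t$. This defines a probability measure $\omega_t$ on $\partial D_t$. For $g:\Z^2\to\mathbb R$ Green's formula gives
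\begin{equation}\label{green}
\omega_t(g)=g(0)+\sum_x(t-a(x))^+\Delta g(x).
\end{equation}
For a field with $\phi_0=0$ we write
\[
B_t=\omega_t(\phi),\qquad R_t=B_t-\lambda t,\qquad\xi_z=\phi_z-B_{a(z)},\qquad Y=\sum_{y\sim0}\phi_y=4B_{1/4}.
\]
The corresponding quantities for the linear interpolation are $\bar B_t$ and $\bar R_t$.

Let $\mathbf P$ be the law of the free field $\psi$ on the whole metric graph, pinned at $0$. The Laplacian of $a\wedge t$ is $\delta_0-\omega_t$, so that $\Cov_{\mathbf P}(B_t,\psi_z)=t\wedge a(z)$. Therefore, under $\mathbf P$, the process $B$ is a standard Brownian motion independent of $\xi$, and $\xi_z$ has variance $a(z)$ at each vertex $z$.

\begin{lemma}\label{lemdom}
Let $\vartheta(t)=\lambda t+C_1\sqrt{t\log(t+3)}$ with $C_1$ large. If $0\notin\Lambda$ and $O\ge0$ is increasing, then $\mu_{\Lambda,f,\eps}(O)\le2\,\mathbf E\,O(\psi+\vartheta\circ a)$. In particular, $m\le C$ and $\mu_{\Lambda,f,\eps}(R_t)\le C\sqrt{t\log(t+3)}$.
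\end{lemma}

\begin{proof}
Put $r(t)=(\vartheta(t)-\lambda t)/2$. We have $\mathbf P(\xi_z<-\lambda a(z)-r)\le e^{-4\pi a(z)-\lambda r}$. So, for large $C_1$, with probability at least $1/2$ both $\xi_z\ge-\lambda a(z)-r(a(z))$ at all vertices and $B_t\ge-r(t)$ for all $t\ge1/4$. In this case $\psi+\vartheta\circ a\ge0$ on $\Z^2$. As $\vartheta$ is concave, $\vartheta\circ a$ is superharmonic off $0$. Given its values outside $\Lambda$, the field $\psi+\vartheta\circ a$ conditioned to be nonnegative on $\Z^2$ is thus a hard wall field with nonnegative boundary values and nonpositive external field. It dominates $\mu_{\Lambda,f,\eps}$.
\end{proof}

\section{The balance of forces}\label{secforce}

\subsection{Integration by parts and comparison with the hard wall}

Let $x\in\Lambda$, and let $O$ have at most linear growth and be Lipschitz in $\phi_x\in(0,\infty)$. Put
\[
\mathcal D_xO=\mu(\one_{\{\phi_x>0\}}\partial_xO)+p_x\,\mu^x\big(O|_{\phi_x=0+}-O|_{\phi_x=0}\big).
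\]
Integration by parts in $\phi_x$ over $(0,\infty)$ yields
\begin{equation}\label{ibp}
\mathcal D_xO=-\mu\big(O(\Delta\phi_x-f)\big)-p_x\,\mu^x\big(O\,(1-\eps(\Delta\phi_x-f))\big).
\end{equation}
For $O=1$ this is
\begin{equation}\label{balance}
\Delta U(x)=f-q_x.
\end{equation}
From now on let $f>0$. Then $h<\infty$ by (\ref{freeineq}), and the limit $\Lambda\uparrow\Z^2$ gives $p(1-\eps m)=f$. We define
\begin{equation}\label{defK}
K=\frac pf=\frac1{1-\eps m},\qquad J(f,\eps)=\int_0^\eps K(f,s)\,ds,\qquad X=\frac f\rho=\frac1{\eps K}=\frac1\eps-m.
\end{equation}
By monotonicity, $1-\eps m_x\ge1/K$ for every $\Lambda$. Since $\rho$ increases and $m$ decreases with $\eps$,
\begin{equation}\label{lip}
0\le X(f,\eps)-X(f,\eps')\le1/\eps-1/\eps'\qquad\text{for }0<\eps\le\eps'.
\end{equation}

\begin{lemma}\label{lemward}
Let $O$ be increasing, $w(x)=\Cov_\mu(O,\phi_x)$ and $d_x(O)=p_x(\mu(O)-\mu^x(O))$. Then $w\ge0$, $d_x(O)\ge0$, $\partial_\eps\mu(O)=-\sum_xd_x(O)$ and, whenever $\mathcal D_xO$ is defined,
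\begin{equation}\label{ward}
d_x(O)\le K\big(\mathcal D_xO+\Delta w(x)\big).
\end{equation}
If $\theta\ge0$ is superharmonic on $\Lambda$, then $\sum_\Lambda\theta_xd_x(O)\le K\sum_\Lambda\theta_x\mathcal D_xO$.
\end{lemma}

\begin{proof}
The signs follow from FKG and $\mu^x\preceq\mu$, and the derivative from (\ref{measure}). Applied to $O-\mu(O)$, formula (\ref{ibp}) reads
\[
\mathcal D_xO+\Delta w(x)=(1-\eps m_x)\,d_x(O)+\eps p_x\Cov_{\mu^x}(O,\Delta\phi_x).
\]
Under $\mu^x$ the function $\Delta\phi_x$ is increasing, which gives (\ref{ward}). Outside $\Lambda$ we have $w=0$ and $\Delta w\ge0$. Hence $\sum_\Lambda\theta\Delta w\le\sum_{\Z^2}\theta\Delta w=\sum_\Lambda w\Delta\theta\le0$.
\end{proof}

\begin{proposition}\label{propshift}
If $\phi^\eps$ has the law $\mu_{\Lambda,f,\eps}$, then $\phi^0-J(f,\eps)\preceq\phi^\eps\preceq\phi^0$.
\end{proposition}

\begin{proof}
Let $O$ be smooth and increasing, with bounded derivatives. Lemma \ref{lemward} with $\theta=1$ gives $\partial_\eps\mu(O)\ge-K\sum_x\mu(\partial_xO)$. The same holds for all translates of $O$. So the mean of $O(\phi^\eps+J(f,\eps))$ is nondecreasing in $\eps$. The upper bound is monotonicity in $\eps$.
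\end{proof}

\begin{lemma}\label{lemtwo}
Let $z\in\Lambda$ and mark the quantities of $\Lambda\setminus\{z\}$ by a prime. Then
\begin{equation}\label{two}
q'_x-q_x=(1-\eps m_x)(p_x'-p_x)+\eps p_x'(m_x-m_x'),\qquad\sum_{x\ne z}(q_x'-q_x)\le m_z+q_z,
\end{equation}
and both terms in the first formula are nonnegative. Moreover,
\begin{equation}\label{two2}
\partial_\eps\log p_z=\sum_{x\neq z}(p_x'-p_x)-p_z\le K\Big(m_z+q_z-\eps\sum_{x\ne z}p_x'(m_x-m_x')\Big)-p_z\le CK.
\end{equation}
\end{lemma}

\begin{proof}
The function $w=U-U'$ is nonnegative and vanishes outside $\Lambda$. By (\ref{balance}), $\Delta w=q'-q$ on $\Lambda\setminus\{z\}$ and $\Delta w(z)=-m_z-q_z$. Now $\sum_\Lambda\Delta w\le0$ gives (\ref{two}), and (\ref{two2}) follows from $1-\eps m_x\ge1/K$.
\end{proof}

\subsection{A priori bounds}

The next lemma says that the field is high wherever contacts are rare.

\begin{lemma}\label{lempatch}
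Let $n$ be large and let $V\subset\Lambda$ satisfy $\operatorname{diam}V\le e^{7n}$ and $f|V|\le1/n$. Let $H$ be the harmonic extension of $\phi|_{\Z^2\setminus V}$. With $\mu$-probability at least $1-Cn\sum_Vp_x$,
\[
H(z)\ge\frac\lambda{2\pi}\log\dist(z,\Z^2\setminus V)-C\log n\qquad\text{for all }z\in V.
\]
\end{lemma}

\begin{proof}
Fix the values outside $V$ and consider the Gaussian field in $V$ with these boundary values and external field $f$. Its mean lies between $H-C$ and $H$. The probability $P(s)$ that it is at least $-s$ on $V$ is log-concave in $s$, and $P(Cn)\ge7/8$. So $P(0)<3/4$ implies $P'(0)/P(0)\ge c/n$. This ratio is the sum over $x\in V$ of the densities of $\phi_x$ at $0+$, given $\phi>0$ on $V$. Hence $\mu(P(0)<3/4)\le(\eps+Cn)\sum_Vp_x$.

Suppose that $P(0)\ge3/4$. Let $d=\dist(z,\Z^2\setminus V)$; as $H\ge0$, we may assume $d\ge n^2$. On the square $Q$ with center $z$ and side $d/n$ we have $H\le(1+C/n)H(z)$. The centered field on $Q$ is the sum of the free field of $Q$ and an independent centered Gaussian field. So the minimum of the former is below $-\max_QH$ with probability at most $1/2$. By \cite{BZ12}, the median of the maximum of the free field in a square of side $r$ is $\frac\lambda{2\pi}\log r-O(\log\log r)$. The assertion follows.
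\end{proof}

\begin{proposition}\label{propJ}
We have
\begin{equation}\label{hJ}
h(f,\eps)\ge\lambda N-C\log(N+K),\qquad J(f,\eps)\le F(\eps)/f+C\log(N+K).
\end{equation}
If $\eps\ge\eps_c/2$, $0<\sigma\le1/2$ and $F(\eps+\sigma)\le f$, then
\begin{equation}\label{apriori}
J(f,\eps)\le C\log(N/\sigma),\qquad K(f,\eps)\le C\sigma^{-1}\log(N/\sigma).
\end{equation}
\end{proposition}

\begin{proof}
The bound on $h$ is trivial if $p>N^{-3}$. Otherwise apply Lemma \ref{lempatch} with $n=N$ to a square around $0$ of volume of order $N^{-3}/p$; note that $p=Kf\ge cf$. The mean of $H(0)$ tends to $h$ as $\Lambda\uparrow\Z^2$. This bounds $h$, and then (\ref{freeineq}) bounds $J$.

If $F(\eps+\sigma)\le f$, then $J(f,\eps+\sigma)\le CN$ by (\ref{freeineq}). Since $sK(f,s)$ is increasing, $K(f,\eps+\sigma/2)\le CN/\sigma$. So (\ref{hJ}) gives $J(f,\eps+\sigma/2)\le C\log(N/\sigma)$, which implies (\ref{apriori}).
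\end{proof}

\section{Analysis of the field seen from a contact point}\label{secpalm}

In this section $n$ is large, $\mu=\mu_{\Lambda,f,\eps}$ and $\mu^\hw=\mu_{\Lambda,f,0}$. We assume the following condition, and constants may depend on $C_0$.

\begin{condition}[admissibility at scale $n$]\label{cond}\leavevmode
\begin{enumerate}
\item $0\notin\Lambda$, $V_{n+2\log n}\subset\Lambda$ and $N\ge n+10\log n$.
\item For $\mu^\hw$, the sum of $p_x$ over $V_{n+2\log n}$ is at most $C_0$.
\item $J(f,\eps)\le C_0\log n$.
\end{enumerate}
\end{condition}

We write $\tO(x)$ for a quantity bounded in modulus by $x(\log n)^C$, and call events of probability $O(n^{-30})$ \emph{negligible}. By Lemma \ref{lemdom}, outside a negligible event
\begin{equation}\label{crude}
Y\le\log n,\qquad\max_{[0,n]}R\le\sqrt n\log n,\qquad\sup_{D_n}|\xi|\le n^2.
\end{equation}
The $L^r$-norms of $Y$ and $\max_{[0,n]}|R|$ are $O(n)$ for every $r$, so negligible events do not affect the estimates below. By (i), $f|V_{n+2\log n}|\le n^{-99}$. In particular, deleting the external field on a subset of $V_n$ changes $\mu$ by a negligible amount in total variation.

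By (\ref{green}) and (\ref{balance}), the right derivative of $u(t)=\mu(B_t)$ is
\begin{equation}\label{slope}
u'(t)=\mu(Y)+\sum_{x\in V_t}(f-q_x)\qquad\text{if }V_t\subset\Lambda.
\end{equation}
As $q_x\ge0$, it is nonincreasing up to the error $f|V_t|$.

\begin{remark}\label{remadm}
Given (i), condition (ii) holds with an absolute constant in two cases. The first is $\Lambda=\Lambda_L\setminus\{0\}$ with $L$ large, by (\ref{two}) and $p(f,0)=f$. The second is $\Lambda=V_{4n}$ with $f|V_{4n}|\le1$, because there (\ref{slope}) and $0\le u(t)\le Ct$ force $u'(2n)\ge-C$.
\end{remark}

\subsection{Comparison with Bessel bridges}

\begin{proposition}\label{propbessel}
There is $b=C\log n$ with the following properties.
\begin{enumerate}
\item Outside a negligible event, $\xi_z\ge2-b-\lambda a(z)$ for all $z\in V_n$.
\item $R$ can be coupled with a three-dimensional Bessel bridge $\beta$ from $0$ to $0$ on $[0,n]$ such that $R\ge\beta-b$ outside a negligible event.
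\item If $N=n+10\log n$, then $\mu(R_t^2)=3t(1-t/N)+\tO(\sqrt n)$ for $t\le n$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Consider first $\mu^\hw$. By (\ref{slope}), $|u'|\le C$ on $[0,n+2\log n]$. Let $z\in V_n$, $t=a(z)$, $t'=t+\log n$, and let $H\ge0$ be harmonic in $D_{t'}$ with boundary values $U$. Then $H(0)=u(t')$ and $H(z)\ge(1-C/n)H(0)$. The function $U-H+H(0)(1-a/t')$ vanishes at $0$ and on $\partial D_{t'}$, and its Laplacian is at most $f$ in between. So it is at least $-1$. It follows that $U(z)\ge u(t')t/t'-C$, and hence $\mu^\hw(\xi_z)\ge-C\log n$. By the Brascamp--Lieb inequality,
\begin{equation}\label{lateral}
\mu^\hw(\xi_z<-\lambda a(z)-r)\le n^Ce^{-4\pi a(z)-\lambda r},\qquad r\ge0.
\end{equation}
Let $\pi$ and $\pi^\hw$ be the densities of $\phi_z$ on $(0,\infty)$. We have $\mu(\cdot\mid\phi_z=s)\preceq\mu^\hw(\cdot\mid\phi_z=s)$ and $(\log\pi)'(s)=\mu(\Delta\phi_z-f\mid\phi_z=s)$. Thus $\pi/\pi^\hw$ is nonincreasing, and by (\ref{two2}) it is at most $e^{CJ}\le n^C$. Given $\phi_z=s$, the event $\{\xi_z<-v\}=\{B_{a(z)}>s+v\}$ is increasing. Therefore $\mu(\xi_z<-v,\phi_z>0)\le n^C\mu^\hw(\xi_z<-v)$. Since $\pi^\hw(s)\ge c\pi^\hw(0+)$ for $s\le1$, also
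\[
\mu(\xi_z<-v,\phi_z=0)\le n^C\int_0^1\pi^\hw(s)\,\mu^\hw(B_{a(z)}>v\mid\phi_z=s)\,ds\le n^C\mu^\hw(\xi_z<1-v).
\]
So (\ref{lateral}) holds for $\mu$ as well. Summing over $z$ gives (i).

(ii) By Proposition \ref{propshift} it suffices to treat $\mu^\hw$. Let $\delta=n^{-40}$. For each integer $j\in[1,n]$ choose $t_j\in[j,j+1]$ such that the sum of $p_x$ over $V=\{z\in\Z^2:|a(z)-t_j|<\delta\}$ is at most $C\delta$. The endpoints of the edges meeting $\partial D_{t_j}$ have distance at least $c\delta e^{2\pi t_j}-C$ from $\Z^2\setminus V$. So Lemma \ref{lempatch} gives $\omega_{t_j}(H)\ge\lambda t_j-C\log n$ with probability at least $1-Cn\delta$. Given the vertex values outside $V$, the field dominates the Gaussian field with these boundary values, under which $B_{t_j}$ has variance at most $1$. Hence $R_{t_j}\ge-C\log n$ for all $j$ outside a negligible event. The increments $R_s-R_t$ have mean $O(|s-t|)$ and are sub-Gaussian with variance parameter $|s-t|$. By chaining, $\min_{[0,n]}R>-b_0$ outside a negligible event, where $b_0=C\log n$.

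Delete the external field on $V_n$ and condition on $\xi$ and on the field outside $D_n$. Then $R$ is a Brownian bridge conditioned on $R_{a(z)}\ge-\xi_z-\lambda a(z)$ for $z\in V_n$. Such conditioned bridges are stochastically increasing in the barrier and in the endpoints \cite[Lemmas 2.6 and 2.7]{CH14}. After conditioning also on $\min R>-b_0$, we get $R\succeq\beta-b_0$.

(iii) The lower bound follows from (ii). For the upper bound it suffices to estimate $\mu^\hw((R_t^+)^2)$. On the event in (i) the barrier above is at most $b$. So $R-b$ is conditionally dominated by a Bessel bridge from $0$ to $R_n^+$, whose second moment at time $t$ is at most $3t(1-t/n)+(R_n^+)^2$. By (\ref{freeineq}), $\mu^\hw(R_n)\le h(f,0)-\lambda n\le C\log n$. With (ii) and (\ref{crude}) this gives $\mu^\hw((R_n^+)^2)=\tO(\sqrt n)$.
\end{proof}

Fix $k\in[n/2-1,n/2]$ such that $a$ takes neither of the values $k$ and $k/2$ on $\Z^2$. Put
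\[
T=\sup\{t\le k:R_t\le b\},\qquad\Gamma_\mu(t)=\Cov_\mu(Y,\one_{\{T<t\}}),\qquad0<t\le k.
\]
The event $\{T<t\}$ is increasing and depends only on the field outside $D_t$. In particular, $\Gamma_\mu\ge0$. We can write $\beta_s=(1-s/n)\tilde\beta_{s/(1-s/n)}$ with a Bessel process $\tilde\beta$. By Pitman's theorem \cite{RY99}, $\inf_{[t,\infty)}\tilde\beta$ has the law of $\sqrt t|G|$, where $G$ is standard normal. Thus
\begin{equation}\label{tailT}
\mu(T\ge t)\le\mathbb P(\sqrt t|G|\le4b)+O(n^{-30})=\tO(t^{-1/2}).
\end{equation}

\begin{lemma}\label{lemGamma}
$\Gamma_\mu(t)=\tO(1/(1+t))$.
\end{lemma}

\begin{proof}
Let $t\ge1$ and let $O$ be the conditional probability of $\{T<t\}$ given the vertex values. It does not depend on $\phi_x$ for $x\in V_{t/2}$, so $\Delta w\ge0$ there by (\ref{ward}). Since $\Delta w(0)=\Gamma_\mu(t)$, (\ref{green}) gives
\[
\tfrac t2\,\Gamma_\mu(t)\le\omega_{t/2}(w)=\mu(R_{t/2})\,\mu(T\ge t)-\mu(R_{t/2};T\ge t).
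\]
This is $\tO(1)$ by Lemma \ref{lemdom}, Proposition \ref{propbessel} (ii) and (\ref{tailT}).
\end{proof}

\subsection{The last exit decomposition}

We show that the distant part of the field acts on $Y$ only through $T$.

\begin{lemma}\label{lemfactor}
There are a measure $\Pi$, which depends only on $\eps,n,b$, and a measure $\Psi_\mu$ on $(0,\sqrt n\log n]$ with the following property. The law of $(Y,T,R_k-b)$ under $\mu$, restricted to $\{T<k/2\}$, is within $O(n^{-12})$ in total variation of
\[
\Pi(dY,dT)\,\exp\Big(-\frac{y^2}{2(k-T)}\Big)\,\Psi_\mu(dy).
\]
\end{lemma}

\begin{proof}
Delete the external field on $V_k$. By the Markov property, the law of the field on $\overline{D_k}$ is $\Phi\prod_{z\in V_k}\mathsf W(\phi_z)\,d\mathbf P$, where $\Phi$ is a function of the values on $\partial D_k$ and $\mathsf W=\one_{(0,\infty)}+\eps\delta_0$. Here the product is expanded over the possible contact sets, and the factors $\delta_0$ mean Gaussian conditioning, multiplied by the corresponding density. Only $\Phi$ depends on $\Lambda$ and $f$.

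Let $\xi^-=\xi|_{\overline{D_{k/2}}}$ and $\xi^+=\xi|_{\partial D_k}$. On the annulus $\{k/2<a<k\}$ we have $\xi=H^-+H^++\xi^\circ$. Here $H^\pm$ is harmonic, equal to $\xi^\pm$ on one boundary and to zero on the other, and under $\mathbf P$ the Gaussian field $\xi^\circ$ is independent of $(B,\xi^-,\xi^+)$. By (\ref{crude}) we may assume $|\xi^\pm|\le n^2$.

\emph{Step 1: the two boundaries hardly interact.} The function $t\mapsto\omega_t(H^\pm)$ is affine and vanishes at both ends, hence everywhere. Let $M(s)$ be the maximum of $|H^+|$ on $\{|a-3k/4|\le s\}$. Harnack's inequality for $M(s)\pm H^+$ gives $M(s-1)\le(1-c)M(s)$. Thus $|H^+|\le e^{-cn}$ on the inner half $\{a\le3k/4\}$ of the annulus. Likewise $|H^-|\le e^{-cn}$ on the outer half. Comparison with $a-k/2$ shows that the normal derivative of $H^+$ on $\partial D_{k/2}$ has $\ell^1$-norm at most $e^{-cn}$. So the Dirichlet inner product of $H^-$ and $H^+$ is $O(n^2e^{-cn})$. This is the only cross term in the joint Gaussian density of the two sets of boundary values. Hence, on $\{|\xi^\pm|\le n^2\}$, the $\mathbf P$-law of $(\xi^-,\xi^+)$ is a product measure up to a factor $1+O(n^2e^{-cn})$.

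\emph{Step 2: the wall in the annulus can be removed.} Let $\mathcal L_s$ be the event that $\xi_z\ge s-b-\lambda a(z)$ at all vertices of the annulus, and $P(s)=\mathbf P(\mathcal L_s\mid\xi^-,\xi^+)$. On $\{T<k/2\}\cap\mathcal L_0$ all factors $\mathsf W(\phi_z)$ in the annulus equal one. Restricted to this event, $(B,\xi^-,\xi^+)$ therefore has the law
\begin{equation}\label{restricted}
P(0)\,\one_{\{T<k/2\}}\,\Phi\prod_{z\in V_{k/2}}\mathsf W(\phi_z)\,d\mathbf P,
\end{equation}
and $\mathcal L_2$ has conditional probability $P(2)/P(0)$. By Proposition \ref{propbessel} (i), this ratio is at least $1-n^{-15}$ outside a set of mass $O(n^{-15})$. As $P$ is log-concave and $P(-3n^2)\ge1-n^{-15}$, we then have $P(2)\ge1-n^{-12}$.

Let $G^-$ be the set of $\xi^-$ which are bounded by $n^2$, satisfy the inequalities of Proposition \ref{propbessel} (i) on $V_{k/2}$, and for which $H^-+\xi^\circ$ satisfies the inequalities of $\mathcal L_1$ on the inner half with probability at least $1-n^{-12}$. Let $G^+$ be the set of $\xi^+$ which are bounded by $n^2$ and for which $H^++\xi^\circ$ has the last property on the outer half. By Step 1, the complement of $G^-\times G^+$ has mass $O(n^{-15})$ under (\ref{restricted}), and $P(0)\ge1-2n^{-12}$ on $G^-\times G^+$. With an error $O(n^{-12})$ we may thus replace $P(0)$ in (\ref{restricted}) by $\one_{G^-}\one_{G^+}$, and the law of $(\xi^-,\xi^+)$ by a product.

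\emph{Step 3.} On $G^-$ the factors $\mathsf W(\phi_z)$ with $a(z)>T$ equal one. In particular, given $\xi^-$, the factors $\delta_0$ pin $R$ only at times before $T$. By (\ref{crude}) we may assume $T\ge1/4$, so that $Y$ is determined by $R|_{[0,T]}$. The weight is now the product of a factor involving $(\xi^-,R|_{[0,T]})$ and the factor $\Phi\one_{G^+}$, which involves $(\xi^+,R_k)$. The reference law of $R$ is that of Brownian motion with drift $-\lambda$. By its last exit decomposition \cite{RY99}, given the path up to $T$, the density of $y=R_k-b$ is $ye^{-\lambda y-y^2/2(k-T)}$ times a function of $T$. Integrating out $\xi^\pm$ and the path, and truncating $y$ by (\ref{crude}), gives the assertion.
\end{proof}

Put $\ell=n/(\log n)^3$ and $\gamma(\mu)=\int_0^\ell\Gamma_\mu(t)\,dt=-\Cov_\mu(Y,T\wedge\ell)$.

\begin{proposition}\label{propinfl}
Let $\mu$ and $\mu'$ be admissible at scale $n$ with the same $\eps$. Then
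\begin{equation}\label{infl}
\mu(Y)-\mu'(Y)=\gamma(\mu)\,\frac{\mu(R_k^2)-\mu'(R_k^2)}{2k^2}+\tO(n^{-3/2}).
\end{equation}
Moreover, if $\sqrt n\le t\le n$ and $O\ge0$ depends only on the field outside $D_t$, then
\begin{equation}\label{decouple}
-\Cov_\mu(Y,O)\le\tO(1/t)\,\mu(O).
\end{equation}
\end{proposition}

\begin{proof}
Let $z_\mu(t)$ be the mass of $e^{-y^2/2(k-t)}\Psi_\mu(dy)$, and let $v_\mu(t)$ be the mean of $y^2$ under the normalized measure. For $t\le\ell$,
\[
(\log z_\mu)'(t)=-\frac{v_\mu(t)}{2(k-t)^2},\qquad v_\mu(t)\le n(\log n)^2,\qquad v_\mu'(t)=\tO(1).
\]
Averaging $v_\mu(T)$ over $\{T<\ell\}$ and using (\ref{tailT}), we find $v_\mu(t)=\mu(R_k^2)+\tO(t+\sqrt n)$. The ratio $g=z_{\mu'}/z_\mu$ varies by a bounded factor on $[0,\ell]$. Both measures give $\{T<\ell\}$ the mass $1-\tO(n^{-1/2})$, so $g$ is bounded. By Lemma \ref{lemfactor}, on $\{T<\ell\}$ the laws of $(Y,T)$ under $\mu'$ and $g(T)\mu$ agree up to $O(n^{-12})$. Comparing masses gives $g(0)=1+\tO(n^{-1/2})$. Hence
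\begin{equation}\label{gprime}
g'(t)=\frac{\mu(R_k^2)-\mu'(R_k^2)}{2k^2}+\tO\Big(\frac{t+\sqrt n}{n^2}\Big)=\tO(1/n).
\end{equation}
Now integrate $(Y-\mu(Y))\one_{\{T<\ell\}}$ with respect to the two laws. Writing $g(T)=g(\ell)-\int_T^\ell g'$, we obtain
\begin{equation}\label{renewal}
\big(\mu(Y)-\mu'(Y)\big)\,\mu'(T<\ell)=\int_0^\ell g'(t)\Gamma_\mu(t)\,dt+\Gamma_{\mu'}(\ell)-g(\ell)\Gamma_\mu(\ell)+O(n^{-10}).
\end{equation}
By Lemma \ref{lemGamma} this gives a first bound, $\mu(Y)-\mu'(Y)=\tO(1/n)$.

Let $\sqrt n\le t\le n$ and $\nu=\mu_{V_{t-1},f,\eps}$. By Remark \ref{remadm}, $\mu$ and $\nu$ are admissible at scale $(t-1)/4$, with a larger $C_0$. The first bound at this scale gives $\mu(Y)-\nu(Y)=\tO(1/t)$. The conditional mean of $Y$ given the vertex values outside $V_{t-1}$ is at least $\nu(Y)$. This proves (\ref{decouple}).

With $O=\one_{\{T\ge t\}}$ we get $\Gamma_\mu(t)=\tO(t^{-3/2})$ for $t\ge\sqrt n$, and likewise for $\mu'$. Inserting this, Lemma \ref{lemGamma} and (\ref{gprime}) into (\ref{renewal}) yields (\ref{infl}).
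\end{proof}

\subsection{Nondegeneracy}

It remains to bound $\gamma(\mu)$ from below. We first show that the contact at the origin is isolated with a probability which is not too small. Let $\zeta=\min\{a(x):x\in\Z^2\setminus\{0\},\ \phi_x=0\}$.

\begin{lemma}\label{lemiso}
$\mu(\zeta>n/2)\ge n^{-o(1)}$.
\end{lemma}

\begin{proof}
Let $\chi(t)=n^{2t/n-1}$, $O_t=\one_{\{\zeta>t\}}$ and $O=1+\int_{n/2}^n\chi'(t)O_t\,dt$. Then $O$ is increasing and $1\le O\le n$. Let $k_0=\frac1{20}\log\log n$ and $\theta=(a\wedge k_0)/k_0$, which is superharmonic on $\Lambda$. We work under the admissible measures $\mu_s=\mu_{\Lambda,f,s}$, $s\le\eps$.

By (\ref{ibp}), $\mathcal D_xO_t=-\mu_s(O_t(\Delta\phi_x-f))$ for $x\in V_t$, while $\mathcal D_xO_t=0$ for $x\notin V_t$. By (\ref{green}), $-\sum_{V_t}\theta_x\Delta\phi_x=\bar R_{k_0}/k_0-\bar R_t'$. Hence
\[
\sum_x\theta_x\mathcal D_xO\le\frac{\mu_s\big((O-1)\bar R_{k_0}\big)}{k_0}-\mu_s\Big(\int_{n/2}^n\chi'(t)O_t\,\bar R_t'\,dt\Big)+nf|V_n|.
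\]
Since $\mu_s(\cdot\mid\zeta>t)\preceq\mu^\hw$, the first term is at most $C\sqrt{\log k_0/k_0}\,\mu_s(O)$. After integration by parts in $t$, the inner integral is bounded in modulus by $4n^{-1}(\log n)\,O\max_{[0,n]}|\bar R|$. By Jensen's inequality, (\ref{crude}) and Proposition \ref{propbessel} (ii), the second term is $\tO(n^{-1/2})\mu_s(O)$. Moreover, $\sum_x(1-\theta_x)d_x(O)\le C|V_{k_0}|\mu_s(O)$ and $|V_{k_0}|=o(\log n)$. Lemma \ref{lemward} now gives, uniformly in $s$,
\[
-\partial_s\log\mu_s(O)\le o(\log n)+o(1)\,K(f,s).
\]
We have $\mu_0(O)=n$ and $J\le C_0\log n$. So $\mu(O)\ge n^{1-o(1)}$, while $O\le1+n\one_{\{\zeta>n/2\}}$.
\end{proof}

\begin{proposition}\label{propseed}
$\gamma(\mu)\ge n^{-o(1)}$.
\end{proposition}

\begin{proof}
Fix a large $M$. Let $t\in[Mb,Mb+1]$, $E=\{T<t\}$ and $\nu=\mu(\cdot\mid\zeta>n/2)$. By FKG and the first inequality in (\ref{tailT}), $\nu(E)\ge\mu(E)\ge n^{-C/M}$. Given the field outside $D_t$, the measure $\nu$ dominates the Gaussian field in $D_t\setminus\{0\}$ with the same boundary values. For that field the mean of $\bar R_{k_0}$ is $k_0R_t/t-o(1)$, for fixed $k_0$. On $E$ we have $R_t>b$. Since also $\nu\preceq\mu^\hw$,
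\[
\nu(\bar R_{k_0}\mid E)-\nu(\bar R_{k_0})\ge\frac{k_0}{2M}-C\sqrt{k_0\log k_0}\ge1
\]
for a suitable $k_0=k_0(M)$. By (\ref{covcond}) and Lemma \ref{lemiso}, $\Cov_\mu(\bar B_{k_0},\one_E)\ge n^{-C/M-o(1)}$.

Let $w(x)=\Cov_\mu(\one_E,\phi_x)\ge0$. For $y\in\Lambda$, the conditional mean of $\phi_y$ given the other vertex values is a function of $\sum_{x\sim y}\phi_x$. Its derivative is the conditional variance of $\phi_y$, which is at least $c$. By FKG, $w(y)\ge c\sum_{x\sim y}w(x)$. Iterating along paths to the neighbors of $0$ gives $\Gamma_\mu(t)\ge c(k_0)\Cov_\mu(\bar B_{k_0},\one_E)$. Integrate over $t$ and recall that $M$ is arbitrary.
\end{proof}

\section{Critical behavior}\label{seccrit}

\subsection{The equation of state}

\begin{proposition}\label{propcrit}
There is $\gamma\in(0,\infty)$ such that $X(f,\eps_c)=\dfrac{3\gamma}{2N}+O\big(N^{-3/2}(\log N)^C\big)$.
\end{proposition}

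\begin{proof}
Let $\eps=\eps_c-n^{-2}$ and $N\in[2n,8n]$. Since $F(\eps_c)=0$, (\ref{apriori}) gives $J(f,\eps)\le C\log n$. For large $L$ the measure $\mu_N=\mu_{\Lambda_L\setminus\{0\},f,\eps}$ is therefore admissible at scale $n$, and also at the scale $n'$ with $n'+10\log n'=N$. By Proposition \ref{propbessel} (iii), $\mu_N(R_k^2)=3k(1-k/N)+\tO(\sqrt n)$. Apply (\ref{infl}) to $\mu_{8n}$ and $\mu_N$, and let $L\to\infty$ along a sequence for which $\gamma(\mu_{8n})$ has a limit $\gamma_n$. Writing $X_N=X(e^{-4\pi N},\eps_c)$, we obtain from (\ref{defK}) and (\ref{lip})
\begin{equation}\label{increment}
X_N-X_{8n}=\frac32\,\gamma_n\Big(\frac1N-\frac1{8n}\Big)+\tO(n^{-3/2}),\qquad N\in[2n,8n].
\end{equation}
For $\tilde n\in[n,2n]$ we can compute $X_{4n}-X_{8n}$ from (\ref{increment}) both at $n$ and at $\tilde n$. This shows $\gamma_n-\gamma_{\tilde n}=\tO(n^{-1/2})$. Hence $\gamma_n=\gamma+\tO(n^{-1/2})$ for some finite $\gamma$. By Proposition \ref{propseed}, $\gamma>0$.

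For $\eps>\eps_c$ we have $X(f,\eps)\le f/\rho(\eps)\to0$ as $f\downarrow0$. By (\ref{lip}), $X_N\to0$. Summing (\ref{increment}) along a geometric sequence finishes the proof.
\end{proof}

\begin{proposition}\label{propderiv}
The function $\eps\mapsto1/K(f,\eps)$ is absolutely continuous. A version of its derivative tends to $-\lambda$ as $N\to\infty$ and $K\to\infty$, uniformly under the constraints $J\le C_0\log N$ and $K\le N^{5/4}$.
\end{proposition}

\begin{proof}
Let $U',p_x',m_x',q_x'$ denote the limits as $L\to\infty$ of the quantities for $\mu'=\mu_{\Lambda_L\setminus\{0\},f,\eps}$. Put $s_x=\eps p_x'(m-m_x')\ge0$ and $S=\sum_{x\ne0}s_x$. The function $w=h-U'$ is bounded. It satisfies $\Delta w(0)=-m-f$ and, for $x\ne0$,
\begin{equation}\label{split}
\Delta w(x)=q_x'-f=(p_x'-p)/K+s_x\ge0.
\end{equation}
So $\omega_t(w)$ is convex and bounded in $t$, whence $\sum_x\Delta w(x)=0$. This means that $\sum_{x\ne0}(p_x'-p)-p=K(m-S)$. Integrate (\ref{two2}) over an interval of $\eps$ and let $L\to\infty$. Fatou's lemma, applied to the equality and to the first inequality there, bounds the increment of $\log p$ from below and from above by the integral of $K(m-S)$. Thus $\partial_\eps(1/K)=-(m-S)$ almost everywhere, and we have to show that $m-S\to\lambda$.

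For large $L$ the measure $\mu'$ is admissible at scale $n=N/2$. Let $t=n/4$. The reflection exchanging $0$ and $x$ shows that $s_x$ is the limit of $\eps d_x(Y)$, computed for $\mu'$. Let $w_1(x)=\Cov_{\mu'}(Y,\phi_x)$. By (\ref{ward}), $\Delta w_1(x)\ge d_x(Y)/K$ if $x\in\Lambda_L$ and $a(x)>1/4$. Hence $r\mapsto\omega_r(w_1)$ is convex for $r\ge1$; it is nonnegative and vanishes for large $r$. Therefore
\[
\sum_{a(x)>t}d_x(Y)\le K\sum_{a(x)>t}\Delta w_1(x)\le\frac{2K}t\,\Cov_{\mu'}(Y,R_{t/2}).
\]
By (\ref{decouple}) with $O=(\sqrt n\log n-R_{t/2})^+$, the covariance is $\tO(n^{-1/2})$. So $\sum_{a(x)>t}s_x=K\,\tO(n^{-3/2})\to0$.

Now let $u(r)=\omega_r(U')$. By (\ref{slope}) and (\ref{split}),
\[
m-\sum_{V_t}s_x=u'(t)-f+\frac1K\sum_{V_t}(p_x'-p),\qquad0\le\frac1K\sum_{V_t}(p_x'-p)\le\frac{C|V_{k_0}|}K+u'(k_0)-u'(t)
\]
for any fixed $k_0\ge2$. The function $u$ is concave, $u(r)\le\lambda r+C\sqrt{r\log(r+3)}$, and $u(2t)\ge2\lambda t-b-1$ by Proposition \ref{propbessel} (ii). Hence $\lambda-o(1)\le u'(t)\le u'(k_0)\le\lambda+C\sqrt{\log k_0/k_0}$. Let first $N,K\to\infty$ and then $k_0\to\infty$.
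\end{proof}

We define $\kappa=6\pi\gamma\eps_c/\lambda$ and $\tau_*=\tau_*(f)=\kappa/\log(1/f)$. Proposition \ref{propcrit} then says that $1/K(f,\eps_c)=(\lambda+o(1))\tau_*$.

\begin{theorem}\label{thmstate}
As $(f,\tau)\to(0,0)$ with $f>0$,
\[
\frac f{\rho(f,\eps_c+\tau)}=\frac{\sqrt{8\pi}}{\eps_c}\Big(\frac\kappa{\log(1/f)}-\tau\Big)^++o\Big(|\tau|+\frac1{\log(1/f)}\Big).
\]
\end{theorem}

\begin{proof}
By Proposition \ref{propcrit} and (\ref{lip}), $K(f,\eps_c+\tau)\to\infty$. Let $\tau_1$ be the largest $\tau\le2\tau_*$ with $X(f,\eps_c+\tau)\ge1/(N\log N)$; it is positive. For $\tau\le\tau_1$ we have $K\le CN\log N$ and $F(\eps_c+\tau)\le C\tau^+\rho(f,\eps_c+\tau)\le Cf\log N$. So $J\le C\log N$ by (\ref{hJ}), and Proposition \ref{propderiv} gives
\begin{equation}\label{linear}
1/K(f,\eps_c+\tau)=\lambda(\tau_*-\tau)+o(|\tau|+\tau_*).
\end{equation}
As the left hand side is positive, $\tau_1<2\tau_*$. Thus $X(f,\eps_c+\tau_1)=1/(N\log N)$ and $\tau_1=(1+o(1))\tau_*$. For $\tau\ge\tau_1$ we have $0\le X\le1/(N\log N)$. The assertion follows from $X=1/(\eps K)$.
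\end{proof}

\subsection{The two phases}

\begin{theorem}\label{thmsing}
As $\tau\downarrow0$,
\[
\tau\log F(\eps_c+\tau)\to-\kappa,\qquad\tau\log\rho(\eps_c+\tau)\to-\kappa,\qquad\tau\,h(\eps_c+\tau)\to\frac\kappa{\sqrt{2\pi}}.
\]
Moreover, the distance from the origin to the nearest contact is $\exp((\kappa/2+o(1))/\tau)$ in $\mu_{\Lambda_L,0,\eps_c+\tau}$-probability, where first $L\to\infty$.
\end{theorem}

\begin{proof}
Let $\eps=\eps_c+\tau$ and fix a small $\delta>0$. For small $\tau$ we have $F(\eps)\le\rho(\eps)$. Choose $f$ with $\tau_*(f)=(1+\delta)\tau$. Theorem \ref{thmstate} gives $K(f,\eps)\le C/(\delta\tau)$. By monotonicity in $f$ and (\ref{hJ}),
\[
\rho(\eps)\le\eps fK\le\frac C{\delta\tau}\,e^{-\kappa/((1+\delta)\tau)},\qquad h(\eps)\ge(\lambda-o(1))N=\frac{\kappa-o(1)}{\sqrt{2\pi}\,(1+\delta)\tau}.
\]
Next choose $f$ with $\tau_*(f)=(1-2\delta)\tau$, and suppose that $F(\eps)\le f$. By (\ref{apriori}), Proposition \ref{propderiv} applies on all of $[\eps_c,\eps-\delta\tau]$. So (\ref{linear}) holds at $(1-\delta)\tau$, where its right hand side is negative for small $\tau$. This is impossible. Hence $F(\eps)>e^{-\kappa/((1-2\delta)\tau)}$, and the first two limits follow.

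Let $\mu=\mu_{\Lambda,0,\eps}$ and $V\subset\Lambda$. Lower the stickiness on $V$ to $s\in[0,\eps]$. The resulting measure is dominated by $\mu_{\Lambda,0,s}$, so its densities satisfy $p_x\ge p(0,s)$ on $V$. Integrating the derivative of $\log Z$ with respect to $s$, we get
\begin{equation}\label{void}
\mu(\phi>0\text{ on }V)\le e^{-F(\eps)|V|}.
\end{equation}
This is trivially true if $V\not\subset\Lambda$. In the limit $\Lambda\uparrow\Z^2$ the same probability is at least $1-\rho(\eps)|V|$. The two bounds prove the last assertion.

Finally, examine the vertices in the order of increasing $a$, and let $x$ be the first one with $\phi_x=0$. Given $x$, the field is dominated by $\mu_{\Lambda\setminus\{x\},0,0}$. By Lemma \ref{lemdom}, centered at $x$, the conditional mean of $\phi_0$ is at most $\vartheta(a(x))+C\sqrt{a(x)}$. By (\ref{void}), the mean of $a(x)$ is at most $\frac1{4\pi}\log(1/F(\eps))+C$. Jensen's inequality gives $h(\eps)\le(\kappa+o(1))/(\sqrt{2\pi}\,\tau)$.
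\end{proof}

\begin{theorem}\label{thmwet}
Let $\phi^\eps$ have the law $\mu_{\Lambda,0,\eps}$. For every $\eps<\eps_c$ there is $J(\eps)<\infty$ such that
\[
\phi^0-J(\eps)\preceq\phi^\eps\preceq\phi^0\qquad\text{for all finite }\Lambda\subset\Z^2,
\]
and $J(\eps)\sim(8\pi)^{-1/2}\log(1/(\eps_c-\eps))$ as $\eps\uparrow\eps_c$. For $\eps=\eps_c$ and $\Lambda\subset\Lambda_L$, $L$ large, the same comparison holds with the shift $C\log\log L$.
\end{theorem}

\begin{proof}
As $f\downarrow0$, $K(f,s)$ increases to a limit $K(0+,s)$. By Theorem \ref{thmstate}, $K(0+,s)\sim1/(\lambda(\eps_c-s))$ as $s\uparrow\eps_c$. Further, $sK$ is increasing in $s$, and $K\le1/(1-Cs)$ for small $s$. So $J(\eps)=\int_0^\eps K(0+,s)\,ds$ is finite and has the stated asymptotics. Let $f\downarrow0$ in Proposition \ref{propshift}.

For the critical case take $f=L^{-5}$. Then $K(f,s)\le C\log L$ for $s\le\eps_c$, and $J(f,\eps_c)\le C\log\log L$ by (\ref{hJ}). By Lemma \ref{lemdom}, the derivative of $m_x$ with respect to the external field is $O(L^2\log L)$. At zero field we therefore have $1-sm_x\ge1/(2K(f,s))$. This is all that was used in Lemma \ref{lemward} and Proposition \ref{propshift}, which now give the shift $2J(f,\eps_c)$.
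\end{proof}

\begin{remark}
In the bulk of $\Lambda_L$ the hard wall field has height of order $\log L$ \cite{BDG01}. So for all $\eps\le\eps_c$ the interface is delocalized, and to leading order its height is not affected by the stickiness.
\end{remark}

\end{document}
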